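\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{{\mathsf T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Overlap gap in the Potts spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the order parameter of the Potts spin glass with $\kappa$ color classes of equal size. For every $\kappa\geq 4$ we prove that, at low temperature, the Parisi measure has an isolated atom at zero. The gap next to this atom stays open down to zero temperature, while the number of points in the support tends to infinity. Both features were predicted by Gross, Kanter and Sompolinsky. We deduce an overlap gap property for the ground states, and show that no stable algorithm finds a near-maximum $\kappa$-cut of a random graph with large constant average degree. This covers local algorithms and polynomials of degree $o(N)$, and it is the opposite of what happens for two colors. The main idea is to write the solution of the multidimensional Parisi equation in terms of a maximum of conditionally independent random variables. This gives a sharp inequality between its second and third derivatives, valid for every order parameter.
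\end{abstract}

\section{Introduction and main results}

In the Potts spin glass, each of $N$ sites carries one of $\kappa$ colors, and a coloring $\sigma$ has energy
\begin{equation}
\frac{1}{\sqrt N}\sum_{i,j\leq N} g_{ij}\I(\sigma_i=\sigma_j),
\label{Potts}
\end{equation}
where the $g_{ij}$ are independent standard Gaussian random variables. The case $\kappa=2$ is the Sherrington-Kirkpatrick (SK) model. If the color classes are required to have equal sizes, the maximum of (\ref{Potts}) governs the maximum $\kappa$-cut of a sparse random graph, which is the largest number of edges whose endpoints can be given different colors \cite{DMS,Sen}. Panchenko \cite{Pan} proved a Parisi formula for the free energy, with a matrix-valued order parameter. Bates and Sohn \cite{BS} showed that, for equal classes, the order parameter reduces to a probability measure on $[0,1]$, as Elderfield and Sherrington \cite{ES} had proposed. These formulas do not say what the optimal measure looks like. Its shape is the reason for the interest in the model in physics, and it is also what decides whether good colorings are easy to find.

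For two colors there are no gaps. The support of the optimal measure is an interval containing zero, according to the recent preprints \cite{Lop} at positive temperature and \cite{OAI} at zero temperature. Under this property, the algorithm of Montanari \cite{Mon} finds near ground states, and a local algorithm of El Alaoui, Montanari and Sellke \cite{AMS} finds near-maximum cuts in random regular graphs of large degree.

Gross, Kanter and Sompolinsky \cite{GKS} predicted a different picture for more colors. In their solution the overlap zero is separated from all other overlaps by a gap. For $\kappa>4$ the gap has positive length as soon as the glass phase appears. At lower temperatures the states split further into a hierarchy. Rigorous work on the Potts model has treated high temperatures \cite{Kim,DK} and the convexity of the Parisi functional \cite{ChenPDE,ChenPotts}. We know of no earlier result on the support at low temperature for a given $\kappa\geq 3$. A gap at the origin is known for Ising $p$-spin models with $p\geq 3$ \cite{AC,CHL,CGPR}, and their phase diagram is studied in \cite{Zhou}. There the gap comes from the vanishing of the covariance to second order at zero. For pair interactions there is no such reason. The answer depends on the unknown minimizer on all of $[0,1]$, through a nonlinear equation in $\kappa-1$ space dimensions.

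To state the results, let $n=\kappa-1$ and represent the colors by the vertices $V=\{v_1,\ldots,v_\kappa\}\subset\Reals^n$ of a regular simplex, normalized so that
\[
v_k\cdot v_l=\kappa\I(k=l)-1,\qquad \sum_k v_k=0,\qquad \frac1\kappa\sum_k v_kv_k^\T=I.
\]
Up to the factor $\kappa/\sqrt2$ and a term that does not depend on $\sigma\in V^N$, the energy (\ref{Potts}) is
\begin{equation}
H_N(\sigma)=\frac{1}{\sqrt{2N}}\sum_{i,j\leq N}g_{ij}\,\sigma_i\cdot\sigma_j .
\label{H}
\end{equation}
Its covariance is $\e H_N(\sigma)H_N(\sigma')=N\|R(\sigma,\sigma')\|^2/2$, where
\[
R(\sigma,\sigma')=\frac1N\sum_{i\leq N}\sigma_i(\sigma_i')^\T
\]
is the overlap matrix. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the Hilbert-Schmidt norm and scalar product of matrices and tensors. Throughout, $N$ is a multiple of $\kappa$, and $\Sigma_N\subset V^N$ is the set of balanced configurations, in which each color is used $N/\kappa$ times. For these, $R(\sigma,\sigma)=I$.

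Given $\beta>0$ and a probability measure $\mu$ on $[0,1]$, put $\gamma(t)=\beta\mu([0,t])$. Let $\Phi$ be the solution on $[0,1]\times\Reals^n$ of
\begin{equation}
\partial_t\Phi+\frac12\bigl(\Delta\Phi+\gamma(t)|\nabla\Phi|^2\bigr)=0,
\qquad
\Phi(1,x)=\phi_\beta(x):=\frac1\beta\log\sum_{v\in V}e^{\beta v\cdot x},
\label{PDE}
\end{equation}
and define
\[
\PP_\beta(\mu)=\Phi(0,0)-\frac n2\int_0^1t\gamma(t)\,dt .
\]
In this notation, the theorem of \cite{Pan,BS} states that
\begin{equation}
\lim_{N\to\infty}\frac1{\beta N}\e\log\sum_{\sigma\in\Sigma_N}e^{\beta H_N(\sigma)}=P(\beta):=\min_\mu\PP_\beta(\mu).
\label{Parisi}
\end{equation}
(The Lagrange multipliers for the class sizes can be set to zero, by symmetry and convexity.) We call a minimizer a Parisi measure. We will not need its uniqueness, for which see \cite{ChenPDE,ChenPotts}. The ground state energy is
\[
E_\kappa:=\lim_{N\to\infty}\frac1N\,\e\max_{\Sigma_N}H_N=\lim_{\beta\to\infty}P(\beta).
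\]

In the normalization (\ref{H}), the critical inverse temperature predicted in \cite{GKS} is $1$ for $\kappa=4$ and is smaller than $1$ for $\kappa\geq5$. We fix any $\beta_0>1$ and assume that
\begin{equation}
\kappa\geq5\ \mbox{ and }\ \beta>0,\qquad\mbox{or}\qquad \kappa=4\ \mbox{ and }\ \beta\geq\beta_0 .
\label{range}
\end{equation}
The constants $c,\delta,L>0$ below depend only on $\kappa$, and on $\beta_0$ when $\kappa=4$. In particular, they are uniform as $\beta\to\infty$. The values of $c$ and $L$ may change from line to line. Our first result describes the support.

\begin{theorem}\label{Th1}
There exists $\delta>0$ such that, under (\ref{range}), every Parisi measure $\mu$ satisfies
\[
\mu(\{0\})>0\qquad\mbox{and}\qquad\mu\bigl((0,\delta]\bigr)=0 .
\]
Moreover, the number of points in the support of $\mu$ tends to infinity as $\beta\to\infty$.
\end{theorem}

The second result shows that the gap costs an extensive amount of free energy. It holds for all small overlap matrices, which need not be symmetric, and for two copies of the system with any correlation between their disorders. For $s\in[0,1]$, let $H^1_N$ and $H^2_N$ be defined by (\ref{H}) with couplings such that the pairs $(g^1_{ij},g^2_{ij})$ are independent and Gaussian with correlation $s$. Let
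\[
\Sigma_N(Q)=\bigl\{(\sigma^1,\sigma^2)\in\Sigma_N^2\mid R(\sigma^1,\sigma^2)=Q\bigr\}.
\]

\begin{theorem}\label{Th2}
There exist $c,\delta>0$ such that the following holds under (\ref{range}). Suppose that $\Sigma_N(Q)$ is not empty, and that either $\|Q\|\leq\delta$ or $s=0$. Then
\begin{equation}
\frac1{\beta N}\e\log\sum_{\Sigma_N(Q)}\exp\beta\bigl(H^1_N(\sigma^1)+H^2_N(\sigma^2)\bigr)\leq 2P(\beta)-c\|Q\|^2,
\label{coupled}
\end{equation}
and
\begin{equation}
\frac1N\,\e\max_{\Sigma_N(Q)}\bigl(H^1_N(\sigma^1)+H^2_N(\sigma^2)\bigr)\leq 2E_\kappa-c\|Q\|^2.
\label{coupled0}
\end{equation}
\end{theorem}

There are only polynomially many values of $Q$. By Gaussian concentration, (\ref{coupled}) therefore implies that, for each $\eps>0$, two samples from the Gibbs measure on $\Sigma_N$ satisfy $\eps\leq\|R\|\leq\delta$ with exponentially small probability.

We now turn to the Erd\H os-R\'enyi graph $G\sim G(N,d/N)$. For $\sigma\in V^N$, let $\cut_G(\sigma)$ be the number of edges whose endpoints have different colors. By \cite{Sen}, for large $N$ and then large $d$,
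\[
\frac1N\max_\sigma\cut_G(\sigma)=\frac{n}{2\kappa}\,d+\frac{E_\kappa}{\kappa}\sqrt d+o(\sqrt d).
\]
A random coloring already achieves the first term. We therefore call $\sigma$ \emph{$\eta$-optimal} for $G$ if
\[
\cut_G(\sigma)\geq\max_{\sigma'}\cut_G(\sigma')-\eta\sqrt d\,N .
\]
An algorithm is any measurable map $\A(G,\omega)\in V^N$, where $\omega$ is an independent random seed. Let $G_\eps$ be obtained from $G$ by resampling the edge indicator of each pair of vertices independently with probability $\eps$. Let $\dist$ denote the Hamming distance.

\begin{theorem}\label{Th3}
For every $\kappa\geq4$ there exist $\eta,\zeta,d_0>0$ with the following property. If $d\geq d_0$ and $N\eps_N\to\infty$, then, uniformly over all algorithms,
\[
\p\bigl(\A(G,\omega)\mbox{ is $\eta$-optimal for }G\bigr)^2\leq
\p\Bigl(\dist\bigl(\A(G,\omega),\A(G_{\eps_N},\omega)\bigr)>\zeta N\Bigr)+o(1).
\]
\end{theorem}

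In words, an algorithm that succeeds with probability bounded away from zero must, with probability bounded away from zero, recolor a positive fraction of the graph when a slowly growing number of edges is changed.

The three theorems rest on one inequality. By symmetry, the second and third derivatives of $\Phi(t,\cdot)$ at the origin are each described by one number,
\begin{equation}
\nabla^2\Phi(t,0)=\chi(t)I,\qquad \nabla^3\Phi(t,0)=\frac{\vartheta(t)}{\kappa}\sum_{k\leq\kappa}v_k^{\otimes3}.
\label{chi}
\end{equation}
A Parisi measure always has $\chi(0)\leq1$, and we will see that the gap follows from $\chi(0)<1$. If $\chi(0)=1$, then optimality at the next order requires $(\kappa-2)\vartheta^2\leq2\gamma\chi^3$ as $t\downarrow0$. On the other hand, we will prove that for \emph{every} measure $\mu$,
\begin{equation}
2\vartheta(t)\geq\chi(t)\bigl(\chi(t)+\gamma(t)\bigr).
\label{key}
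\end{equation}
Since $(\chi+\gamma)^2\geq4\chi\gamma$, these two inequalities are incompatible for $\kappa\geq5$. For $\kappa=4$ they force $\gamma=\chi$, which we rule out when $\beta>1$. No knowledge of the minimizer is needed. This matters because, by the last part of Theorem \ref{Th1}, no fixed number of levels of replica symmetry breaking describes it at all low temperatures.

\medskip\noindent
\emph{Remark 1.} For $\mu=\delta_0$ we have $\chi=\gamma=\beta$ and $\vartheta=\beta^2$, so (\ref{key}) is an equality and $(\kappa-2)\vartheta^2-2\gamma\chi^3=(\kappa-4)\beta^4$. This is the coefficient that singles out $\kappa=4$ in the expansion near the critical point in \cite{GKS}, and in the reconstruction problem on trees \cite{Sly,MSS}. Inequality (\ref{key}) shows that, for $\kappa\geq4$, replica symmetry breaking cannot reverse its sign. For $\kappa\geq5$, Theorem \ref{Th1} implies in particular that the glass transition is discontinuous: whenever $\mu\neq\delta_0$, its nonzero support lies above $\delta$.

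\medskip\noindent
\emph{Remark 2.} Here are two classes of algorithms whose success probability tends to zero by Theorem \ref{Th3}. Suppose first that the color of each vertex is a function of its $r$-neighborhood, decorated with independent labels, and that $d^r\leq N^{1-a}$ for some $a\in(0,1)$. With $\eps_N=N^{-1+a/2}$, only $o(N)$ of these neighborhoods change on average. Suppose next that $f(G)\in(\Reals^n)^N$ is a polynomial of degree $D=o(N)$ in the edge indicators with $\e|f|^2=O(N)$, and that the color of vertex $i$ is drawn from a distribution that is a Lipschitz function of $f_i$. Since $\e|f(G)-f(G_\eps)|^2\leq2\eps D\,\e|f|^2$, we can take $\eps_N=(ND)^{-1/2}$.

\medskip\noindent
\emph{Remark 3.} The proof of Theorem \ref{Th3} applies, after a change of sign, to the problem of splitting $G$ into $\kappa$ equal parts with as few edges between them as possible.

\medskip\noindent
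\emph{Remark 4.} We do not settle the case $\kappa=3$, where (\ref{key}) holds but gives no contradiction. We do not prove that the support is infinite at a fixed finite $\beta$. Theorems \ref{Th1} and \ref{Th2} concern the balanced model, which is the one relevant for cuts. Without this constraint the color symmetry can be broken \cite{Mou}, and (\ref{Parisi}) is then not the free energy.

\medskip
Section \ref{Sec2} collects the optimality conditions, together with bounds that are uniform in $\beta$. Section \ref{Sec3} contains the main new step, the proof of (\ref{key}). Theorem \ref{Th1} is proved in Section \ref{Sec4}. In Section \ref{Sec5} we obtain Theorem \ref{Th2} from a two-replica bound, following the strategy used for Ising spins in \cite{Tal,CHL,CGPR}. In Section \ref{Sec6} we pass to sparse graphs. The use of overlap gaps against algorithms goes back to \cite{GS}, and the form of the argument used there is taken from \cite{GJW,HS}.

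\section{Optimality conditions and uniform regularity}\label{Sec2}

If $\gamma=m$ on $[t,t+h)$, then (\ref{PDE}) is solved on this interval by the Cole-Hopf formula
\begin{equation}
\Phi(t,x)=\frac1m\log\e\exp m\Phi(t+h,x+\sqrt h\,z),
\label{CH}
\end{equation}
where $z$ is a standard Gaussian vector. For $m=0$ the right side is read as an expectation. The solution for general $\mu$ is the limit of the solutions for step functions. We use the following standard facts for fixed $\beta$; see \cite{ChenPDE}, and \cite{AC,JT} for the scalar case. The function $\Phi$ is convex in $x$. Its spatial derivatives of positive order are bounded and continuous, and they depend continuously on $\gamma\in L^1$. Its gradient takes values in the convex hull of $V$, so $|\nabla\Phi|^2\leq n$.

Permutations of the colors act on $\Reals^n$ by orthogonal maps that leave $\Phi(t,\cdot)$ invariant. There is no nonzero invariant linear form. The invariant forms of degrees two and three are the multiples of $|x|^2$ and of $\sum_k(v_k\cdot x)^3$. This gives $\nabla\Phi(t,0)=0$ and (\ref{chi}), with $\chi(t)\geq0$.

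Let $W$ be a Brownian motion in $\Reals^n$, and define $X$ and $\Gamma$ by
\[
dX_t=\gamma(t)\nabla\Phi(t,X_t)\,dt+dW_t,\quad X_0=0,\qquad
\Gamma(t)=\frac1n\e|\nabla\Phi(t,X_t)|^2 .
\]
Write $A_t=\nabla^2\Phi(t,X_t)$ and $T_t=\nabla^3\Phi(t,X_t)$. Differentiating (\ref{PDE}) in $x$ and using It\^o's formula, we get
\begin{equation}
d\nabla\Phi(t,X_t)=A_t\,dW_t,\qquad dA_t=-\gamma(t)A_t^2\,dt+T_t\,dW_t .
\label{Ito}
\end{equation}
Hence $\Gamma(0)=0$, the derivative $\Gamma'$ is Lipschitz, and
\begin{equation}
\Gamma'(t)=\frac1n\e\|A_t\|^2,\qquad
\Gamma''(t)=\frac1n\e\bigl(\|T_t\|^2-2\gamma(t)\tr A_t^3\bigr)\ \mbox{ a.e.}
\label{Gamma}
\end{equation}
In particular, $\Gamma'(0)=\chi(0)^2$. Let
\[
K(t)=\int_0^t(\Gamma(u)-u)\,du .
\]

Suppose that $\tilde\Phi$ is the solution for another function $\tilde\gamma$. Subtracting the two equations gives a linear equation for $\tilde\Phi-\Phi$, with drift $\tilde\gamma(\nabla\Phi+\nabla\tilde\Phi)/2$ and source $(\tilde\gamma-\gamma)|\nabla\Phi|^2/2$. The Feynman-Kac formula then shows that
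\begin{equation}
\sup|\tilde\Phi-\Phi|\leq\frac n2\int_0^1|\tilde\gamma-\gamma|\,dt,
\label{Lip}
\end{equation}
and that
\begin{equation}
\frac{d}{d\eps}\PP_\beta\bigl((1-\eps)\mu+\eps\tilde\mu\bigr)\Big|_{\eps=0+}
=\frac n2\int_0^1(\tilde\gamma-\gamma)(\Gamma(t)-t)\,dt
=\frac{n\beta}2\int K\,d(\mu-\tilde\mu).
\label{deriv}
\end{equation}
The next lemma is the analogue of familiar conditions for Ising spins \cite{AC,JT}.

\begin{lemma}\label{LemOpt}
Let $\mu$ be a Parisi measure. Then the following hold.
\begin{enumerate}
\item[(i)] $K\leq0$ on $[0,1]$, and $K=0$ on $\supp\mu$. If $0\notin\supp\mu$, then $\chi(0)=1$.
\item[(ii)] $\Gamma(t)=t$ and $\Gamma'(t)\leq1$ for $t\in\supp\mu$.
\item[(iii)] $\int_0^1\gamma(t)\,dt=\chi(0)\leq1$. In particular, $\gamma(t)\leq(1-t)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $\tilde\mu$ to be a point mass in (\ref{deriv}) shows that $K$ attains its maximum at every point of $\supp\mu$. Since $|\nabla\phi_\beta|^2<n$, we have $K'(1)<0$, so $1\notin\supp\mu$. Thus (ii) holds at all positive points of the support.

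Let $q=\min\supp\mu$. If $q=0$, then $\max K=K(0)=0$. If $q>0$, then $\gamma=0$ on $[0,q)$, and $\Gamma$ is convex on $[0,q]$ by (\ref{Gamma}). Since $\Gamma(0)=0$ and $\Gamma(q)=q$, we get $\Gamma(t)\leq t$ on this interval. But $K(q)\geq K(0)=0$, so $\Gamma(t)=t$ on $[0,q]$. This proves (i). Since $K\leq0$ and $K(0)=K'(0)=0$, we also get $\chi(0)^2=\Gamma'(0)\leq1$, which completes (ii).

Finally, $\Delta\phi_\beta=\beta(n-|\nabla\phi_\beta|^2)$. Taking the trace and the expectation in (\ref{Ito}) gives
\[
\chi(0)=\beta(1-\Gamma(1))+\int_0^1\gamma\,\Gamma'\,dt=\beta\int(1-\Gamma)\,d\mu=\beta\int(1-t)\,d\mu(t)=\int_0^1\gamma\,dt,
\]
where the third equality uses (ii).
\end{proof}

By (iii), a Parisi measure has $\gamma\leq4$ on $[0,3/4]$, whatever the value of $\beta$. Parabolic smoothing turns this into uniform bounds on the derivatives. We state them in a form that also applies to two replicas.

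\begin{lemma}\label{LemReg}
Let $U$ solve the differential equation in (\ref{PDE}) on $[0,1]\times\Reals^D$, where $D\leq2n$, and suppose that its spatial derivatives of positive order are bounded. Suppose that $|\nabla U|^2\leq2n$ and that $0\leq\gamma\leq4$ on $[0,3/4]$. Then $\|\nabla^kU\|\leq L_k$ on $[0,1/2]\times\Reals^D$ for each $k\geq1$, where $L_k$ depends only on $k$ and $\kappa$.
\end{lemma}

\begin{proof}
Fix $3/4=b_1>b_2>\cdots>1/2$. Suppose that the derivatives of orders $1,\ldots,k$ are bounded on $[0,b_k]$ in terms of $k$ and $\kappa$, and let $M(t)=\sup_x\|\nabla^{k+1}U(t,x)\|$. Then $\|\nabla^k|\nabla U|^2\|\leq L(1+M)$ on $[0,b_k]$. Apply Duhamel's formula to $\nabla^kU$ and put one more derivative on the heat kernel. This gives
\[
M(t)\leq L(b_k-t)^{-1/2}+L\int_t^{b_k}(u-t)^{-1/2}(1+M(u))\,du .
\]
Iterating this inequality once and using Gronwall's lemma, we get $M(t)\leq L(b_k-t)^{-1/2}$. This bounds $M$ on $[0,b_{k+1}]$ and completes the induction.
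\end{proof}

\section{A lower bound on the third derivative}\label{Sec3}

In this section $\mu$ is an arbitrary probability measure on $[0,1]$.

\begin{lemma}\label{LemKey}
For $\kappa\geq3$, the inequality (\ref{key}) holds for all $t\in[0,1)$.
\end{lemma}

The proof uses a class of functions that is preserved by the Parisi recursion. Random variables $\eta_1,\ldots,\eta_\kappa$ are called conditionally i.i.d.\ if there is a random distribution function $F$ given which they are independent with common distribution function $F$. For $m>0$, let $\CC_m$ be the set of functions $f\colon\Reals^\kappa\to\Reals$ of the form
\begin{equation}
e^{mf(y)}=\e\exp\Bigl(m\max_{k\leq\kappa}(y_k+\eta_k)\Bigr)
\label{class}
\end{equation}
with $\eta_1,\ldots,\eta_\kappa$ conditionally i.i.d. Shifting all the $\eta_k$ shows that $\CC_m$ is closed under adding constants. Representations of this type are classical for max-stable distributions \cite{dH,Mai}, and the Poisson construction below is one level of a Ruelle probability cascade.

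\begin{lemma}\label{LemClass}
The classes $\CC_m$ have the following properties.
\begin{enumerate}
\item[(i)] The function $\beta^{-1}\log\sum_ke^{\beta y_k}$ belongs to $\CC_m$ for all $m<\beta$.
\item[(ii)] If $f\in\CC_m$ and $z\in\Reals^\kappa$ has i.i.d.\ Gaussian coordinates, then the function $y\mapsto m^{-1}\log\e e^{mf(y+z)}$ belongs to $\CC_m$.
\item[(iii)] If $0<m'<m$, then $\CC_m\subseteq\CC_{m'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_m$ denote a Gumbel random variable with $\p(\xi_m\leq u)=\exp(-e^{-mu})$. Then $\e e^{m'\xi_m}<\infty$ for $0<m'<m$.

For (i), take the $\eta_k$ to be independent copies of $\xi_\beta$. Then $\max_k(y_k+\eta_k)$ has the law of $\beta^{-1}\log\sum_ke^{\beta y_k}+\xi_\beta$, so (\ref{class}) holds after a shift.

For (ii), take $z$ independent of everything else and replace $\eta_k$ by $\eta_k+z_k$.

For (iii), let $(a_j)$ be a Poisson process on $\Reals$ with intensity $me^{-ma}\,da$. Let $(F^j,\eta^j)$ be independent copies of the pair $(F,\eta)$ that represents $f$, and put
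\[
\eta_k'=\max_j(a_j+\eta^j_k).
\]
Given all the $a_j$ and $F^j$, the variables $\eta_1',\ldots,\eta_\kappa'$ are i.i.d. We can exchange the two maxima,
\[
\max_k(y_k+\eta_k')=\max_j\Bigl(a_j+\max_k(y_k+\eta_k^j)\Bigr).
\]
By the marking theorem and (\ref{class}), the expected number of $j$ for which the bracket exceeds $u$ is $e^{m(f(y)-u)}$. The left side therefore has the law of $f(y)+\xi_m$. Hence $\e\exp m'\max_k(y_k+\eta'_k)$ is a constant multiple of $e^{m'f(y)}$.
\end{proof}

Conditional independence enters through the following inequality.

\begin{lemma}\label{LemCS}
Let $\kappa\geq3$, let $f\in\CC_m$ be three times continuously differentiable, and put $\Psi=e^{mf}$. Then, at $y=0$,
\[
(\partial_1\partial_2\Psi)^2\leq(\partial_1\Psi)\,(\partial_1\partial_2\partial_3\Psi).
\]
\end{lemma}

\begin{proof}
By (\ref{class}),
\[
\Psi(y)=\e\int_\Reals me^{mu}\Bigl(1-\prod_{k\leq\kappa}F(u-y_k)\Bigr)\,du .
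\]
For $h>0$, let $D_k\Psi(y)=\Psi(y+he_k)-\Psi(y)$. Then, for $j=1,2,3$,
\[
(-1)^{j-1}D_1\cdots D_j\Psi(0)=\e\int_\Reals me^{mu}\bigl(F(u)-F(u-h)\bigr)^jF(u)^{\kappa-j}\,du .
\]
The integrand for $j=2$ is the geometric mean of the integrands for $j=1$ and $j=3$. Apply the Cauchy-Schwarz inequality, divide by $h^4$ and let $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemKey}]
Fix $t$. We can approximate $\gamma$ in $L^1$ by nondecreasing step functions with values in $(0,\beta)$ on $[0,1)$, whose values at $t$ converge to $\gamma(t)$. So we may assume that $\gamma$ is such a step function. For $y\in\Reals^\kappa$, put
\[
\bar y=\frac1\kappa\sum_ky_k,\qquad x(y)=\frac1\kappa\sum_ky_kv_k,\qquad f_u(y)=\bar y+\Phi(u,x(y)).
\]
Since $v_k\cdot x(y)=y_k-\bar y$, we have $f_1(y)=\beta^{-1}\log\sum_ke^{\beta y_k}$. If $z\in\Reals^\kappa$ has independent centered Gaussian coordinates of variance $\kappa h$, then $x(z)$ has covariance $hI$ and is independent of $\bar z$. Therefore, if $\gamma=m$ on $[u,u+h)$, formula (\ref{CH}) gives
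\[
f_u(y)=\frac1m\log\e e^{mf_{u+h}(y+z)}+\mbox{const}.
\]
As we move backward in time, $\gamma$ can only decrease. By Lemma \ref{LemClass} and induction over the steps, $f:=f_t$ belongs to $\CC_m$ with $m=\gamma(t)$.

Write $\chi=\chi(t)$ and $\vartheta=\vartheta(t)$. We have
\[
\sum_k(v_k\cdot v_1)(v_k\cdot v_2)(v_k\cdot v_3)=3n-(\kappa-3)=2\kappa .
\]
So (\ref{chi}) gives, at $y=0$ and for $k\neq l$,
\[
\partial_kf=\frac1\kappa,\qquad\partial_k\partial_lf=-\frac{\chi}{\kappa^2},\qquad\partial_1\partial_2\partial_3f=\frac{2\vartheta}{\kappa^3}.
\]
For $\Psi=e^{mf}$ this means that
\[
\frac{\partial_1\Psi}{m\Psi}=\frac1\kappa,\qquad
\frac{\partial_1\partial_2\Psi}{m\Psi}=\frac{m-\chi}{\kappa^2},\qquad
\frac{\partial_1\partial_2\partial_3\Psi}{m\Psi}=\frac{2\vartheta-3m\chi+m^2}{\kappa^3}.
\]
Lemma \ref{LemCS} now reads $(m-\chi)^2\leq2\vartheta-3m\chi+m^2$, which is (\ref{key}).
\end{proof}

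\section{The support of the Parisi measure}\label{Sec4}

From now on $\mu$ is a Parisi measure, $\chi=\chi(0)$, and (\ref{range}) holds. By Lemma \ref{LemReg} and (\ref{PDE}), the spatial derivatives of $\Phi$ of positive order are bounded and Lipschitz on $[0,1/2]\times\Reals^n$, uniformly in $\beta$. We first deal with the degenerate case $\gamma\approx\chi\approx1$, which matters only for four colors.

\begin{lemma}\label{LemFour}
If $\beta\geq\beta_0>1$, then $\gamma(a)\leq1-2a$ for some $a\in(0,1/4]$ that depends only on $\kappa$ and $\beta_0$.
\end{lemma}

\begin{proof}
Let $\tilde\Phi$ be the solution of (\ref{PDE}) with $\tilde\gamma=1$ on $[0,1)$, and define $\tilde\chi$ by $\nabla^2\tilde\Phi(0,0)=\tilde\chi I$. Then $e^{\tilde\Phi(0,x)}=\e e^{\phi_\beta(x+z)}$. Since $|\nabla\phi_\beta|^2=n-\Delta\phi_\beta/\beta$, taking the Laplacian at $x=0$ gives
\[
n\tilde\chi=n+\Bigl(1-\frac1\beta\Bigr)\frac{\e\, e^{\phi_\beta(z)}\Delta\phi_\beta(z)}{\e\, e^{\phi_\beta(z)}} .
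\]
We have $0\leq\phi_\beta\leq\phi_1$ and $\Delta\phi_\beta\geq0$. Also, $\e\Delta\phi_\beta(z)=\e\,z\cdot\nabla\phi_\beta(z)$ is positive and increasing in $\beta$, because $z\cdot\nabla\phi_\beta(z)$ is the mean of $v\cdot z$ under the weights $e^{\beta v\cdot z}$. Hence $\tilde\chi\geq1+c$.

Suppose that $\gamma(a)>1-2a$. Then $\int(1-\gamma)_+\leq3a$ by monotonicity. Since $\int\gamma\leq1$, it follows that $\int|\gamma-1|\leq6a$, and (\ref{Lip}) gives $\sup|\Phi-\tilde\Phi|\leq3na$. At time zero both functions have third derivatives bounded by $L$. Comparing their second differences with step $a^{1/3}$, we get $|\chi-\tilde\chi|\leq La^{1/3}$. For small $a$ this contradicts $\chi\leq1$.
\end{proof}

The next lemma says that the overlap zero is strictly stable, uniformly in the temperature.

\begin{lemma}\label{LemStable}
Under (\ref{range}), $\chi^2\leq1-c$.
\end{lemma}

\begin{proof}
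Since $\sum_{k,l}(v_k\cdot v_l)^3=\kappa(n^3-n)=\kappa^2n(\kappa-2)$, we have
\[
\|\nabla^3\Phi(t,0)\|^2=n(\kappa-2)\vartheta(t)^2 .
\]
For $t\leq1/2$ we have $\e|X_t|\leq L\sqrt t$ and $|\chi(t)-\chi|\leq Lt$. By (\ref{Gamma}) and Lemma \ref{LemKey}, for almost all such $t$,
\begin{align*}
\Gamma''(t)&\geq(\kappa-2)\vartheta(t)^2-2\gamma(t)\chi(t)^3-L\sqrt t\\
&\geq\frac{\chi^2}4\Bigl((\kappa-2)(\chi+\gamma(t))^2-8\chi\gamma(t)\Bigr)-L\sqrt t\\
&=\frac{\chi^2}4\Bigl((\kappa-4)(\chi+\gamma(t))^2+2(\chi-\gamma(t))^2\Bigr)-L\sqrt t .
\end{align*}
Let $a=1/4$ if $\kappa\geq5$, and let $a$ be given by Lemma \ref{LemFour} if $\kappa=4$. If $\chi<1-a$, there is nothing to prove. Otherwise the last bracket is at least $a^2$ for $t\leq a$. For $\kappa\geq5$ this comes from its first term, and for $\kappa=4$ from its second. Hence $\Gamma''\geq a^2/16$ almost everywhere on an interval $[0,t_0]$, where $t_0>0$ depends only on $\kappa$ and $\beta_0$. By Lemma \ref{LemOpt}(i),
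\[
0\geq K(t_0)\geq(\chi^2-1)\frac{t_0^2}2+\frac{a^2t_0^3}{96},
\]
and so $1-\chi^2\geq a^2t_0/48$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Since $|\Gamma''|\leq L$ on $[0,1/2]$, Lemma \ref{LemStable} gives $\Gamma(t)-t\leq-ct+Lt^2<0$ on $(0,\delta]$, for some $\delta\leq1/2$. By Lemma \ref{LemOpt}(ii), this interval contains no point of the support. By Lemma \ref{LemOpt}(i) and $\chi<1$, we have $0\in\supp\mu$. Being isolated, this point is an atom.

The last statement is the Potts analogue of a theorem of Auffinger, Chen and Zeng \cite{ACZ} for Ising spins. We prove it by compactness. Suppose that the support has bounded cardinality along a sequence $\beta\to\infty$. By Lemma \ref{LemOpt}(iii), $\beta\int(1-t)\,d\mu\leq1$, so the largest point of the support tends to $1$. Passing to a subsequence, we find a fixed $\ell>0$ and points $b=b(\beta)\in\supp\mu$ such that $b\to1$ and $\gamma$ equals a constant $m$ on $[b-\ell,b)$. Since $\int\gamma\leq1$, we have $m\leq1/\ell$ and $|X_t-W_t|\leq\sqrt n$ for all $t$.

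On $[b-\ell,b]$ the process $X$ is the Doob transform of Brownian motion by $e^{m\Phi}$. If $p_\ell$ is the heat kernel, the density of $X_b$ at $x$ is therefore
\[
\e\Bigl[p_\ell(x-X_{b-\ell})\exp m\bigl(\Phi(b,x)-\Phi(b-\ell,X_{b-\ell})\bigr)\Bigr].
\]
By (\ref{CH}) and $|\nabla\Phi|^2\leq n$, this density is bounded below on the unit ball $B$, uniformly in $\beta$. Put $u_\beta=\nabla\Phi(b,\cdot)$. The relations $\Gamma'(b)\leq1$ and $\Gamma(b)=b$ now give
\[
\sup_\beta\int_B\|\nabla u_\beta\|^2\,dx<\infty,\qquad\int_B(n-|u_\beta|^2)\,dx\to0 .
\]
By Rellich's theorem, a subsequence converges in $L^2(B)$ to some $u\in H^1(B)$. This limit takes values in the convex hull of $V$ and satisfies $|u|^2=n$, so it takes values in $V$. A function in $H^1(B)$ with finitely many values is constant, so $u$ equals some $v_k$. But $\int_Bu_\beta\,dx=0$ by symmetry, which is a contradiction.
\end{proof}

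\section{Coupled copies via Guerra's interpolation}\label{Sec5}

Fix $s\in[0,1]$ and $Q$ with $\Sigma_N(Q)$ not empty, and let $F_N(s,Q)$ denote the left side of (\ref{coupled}). We view a pair $(\sigma^1,\sigma^2)$ as a single configuration with spins in $\Reals^{2n}$. The overlap of two such pairs is a $2n\times2n$ matrix $\pi$ with blocks $\pi^{11},\pi^{12},\pi^{21},\pi^{22}$. The Hamiltonian $H^1_N(\sigma^1)+H^2_N(\sigma^2)$ has covariance $N\Xi(\pi)$, where
\[
\Xi(\pi)=\frac12\bigl(\|\pi^{11}\|^2+\|\pi^{22}\|^2+s\|\pi^{12}\|^2+s\|\pi^{21}\|^2\bigr),\qquad
\nabla\Xi(\pi)=\begin{pmatrix}\pi^{11}&s\pi^{12}\\ s\pi^{21}&\pi^{22}\end{pmatrix}.
\]
Both $\Xi$ and $\nabla\Xi$ are nondecreasing on positive-semidefinite matrices, as one sees by writing them as convex combinations of the cases $s=0$ and $s=1$. For an $n\times n$ matrix $\lambda$ and $x=(x^1,x^2)\in\Reals^{2n}$, let
\begin{equation}
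\phi^\lambda_\beta(x)=\frac1\beta\log\sum_{v,v'\in V}\exp\beta\bigl(v\cdot x^1+v'\cdot x^2+v^\T\lambda v'\bigr).
\label{terminal}
\end{equation}
We need the following version of the bounds of Guerra \cite{Gue} and Talagrand \cite[Section 15.7]{Tal}.

\begin{lemma}\label{LemGT}
Let $0<m_0\leq\cdots\leq m_{r-1}\leq\beta$, and consider positive-semidefinite matrices
\[
0=\pi_0\leq\pi_1\leq\cdots\leq\pi_r=\begin{pmatrix}I&Q\\Q^\T&I\end{pmatrix}.
\]
Let $z_p$ be a centered Gaussian vector with covariance $\nabla\Xi(\pi_{p+1}-\pi_p)$. Define $U_r=\phi_\beta^\lambda$ and $U_p(x)=m_p^{-1}\log\e\exp m_pU_{p+1}(x+z_p)$. Then
\[
F_N(s,Q)\leq U_0(0)-(\lambda,Q)-\frac12\sum_{p<r}m_p\bigl(\Xi(\pi_{p+1})-\Xi(\pi_p)\bigr).
\]
\end{lemma}

\begin{proof}
We follow \cite[Section 2]{Pan}. By continuity, assume that the numbers $m_p/\beta$ are strictly increasing and smaller than $1$. Let $(w_\alpha)_{\alpha\in\mathbb N^r}$ be the weights of the Ruelle probability cascade with these parameters \cite[Section 2.3]{SKbook}, and let $\alpha\wedge\alpha'$ be the length of the common initial segment of $\alpha$ and $\alpha'$. Let $Z_i^\alpha\in\Reals^{2n}$ for $i\leq N$, and $Y^\alpha\in\Reals$, be independent Gaussian processes with covariances $\nabla\Xi(\pi_{\alpha\wedge\alpha'})$ and $\Xi(\pi_{\alpha\wedge\alpha'})$ respectively. On $\Sigma_N(Q)\times\mathbb N^r$, with reference weights $w_\alpha$, consider the Hamiltonian
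\[
\sqrt u\,\bigl(H^1_N(\sigma^1)+H^2_N(\sigma^2)+\sqrt N\,Y^\alpha\bigr)+\sqrt{1-u}\,\sum_{i\leq N}Z_i^\alpha\cdot(\sigma^1_i,\sigma^2_i).
\]
Let $\varphi(u)$ be the expected logarithm of its partition function at inverse temperature $\beta$, divided by $\beta N$. Every pair in $\Sigma_N(Q)$ has self-overlap $\pi_r$, so the diagonal term in the Gaussian integration by parts vanishes. If $\pi$ is the overlap of two replicas, we obtain
\[
\varphi'(u)=-\frac\beta2\,\e\bigl\la\Xi(\pi-\pi_{\alpha\wedge\alpha'})\bigr\ra_u\leq0 .
\]
By \cite[Theorem 2.9]{SKbook},
\[
\varphi(1)=F_N(s,Q)+\frac12\sum_{p<r}m_p\bigl(\Xi(\pi_{p+1})-\Xi(\pi_p)\bigr).
\]
At $u=0$, add the term $N(\lambda,R(\sigma^1,\sigma^2)-Q)$ to the Hamiltonian, which vanishes on $\Sigma_N(Q)$. Then extend the sum to all of $V^N\times V^N$. The same theorem gives $\varphi(0)\leq U_0(0)-(\lambda,Q)$.
\end{proof}

Let $U^\lambda$ solve the differential equation in (\ref{PDE}) on $[0,1]\times\Reals^{2n}$, with the terminal condition (\ref{terminal}) and with the function $\gamma$ of the Parisi measure. The second derivative of (\ref{terminal}) in $\lambda$ can be of order $\beta$. The next lemma shows that this growth disappears at earlier times.

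\begin{lemma}\label{LemLambda}
For all $t\leq1/2$, $x\in\Reals^{2n}$ and $\lambda$,
\[
U^\lambda(t,x)\leq\Phi(t,x^1)+\Phi(t,x^2)+\nabla\Phi(t,x^1)^\T\lambda\,\nabla\Phi(t,x^2)+L\|\lambda\|^2 .
\]
\end{lemma}

\begin{proof}
By approximation, we may assume that $\gamma$ is a step function with values in $(0,\beta)$ and $\gamma\leq4$ on $[0,3/4]$. For $\lambda=0$ the recursion (\ref{CH}) splits, and $U^0(t,x)=\Phi(t,x^1)+\Phi(t,x^2)$. The derivative of $U^{\eps\lambda}(t,x)$ at $\eps=0$ is the average of $\nabla\phi_\beta(\cdot)^\T\lambda\nabla\phi_\beta(\cdot)$ under the successive changes of measure in (\ref{CH}). These are product measures, so the derivative equals $\nabla\Phi(t,x^1)^\T\lambda\nabla\Phi(t,x^2)$.

To bound the second derivative, use \cite[Theorem 2.9]{SKbook} to write
\[
U^{\eps\lambda}(t,x)=\frac1\beta\,\e\log\sum_\alpha w_\alpha\sum_{v,v'}\exp\beta\bigl((x+Z^\alpha)\cdot(v,v')+\eps v^\T\lambda v'\bigr),
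\]
where the cascade $(w_\alpha)$ and the Gaussian field $(Z^\alpha)$ do not depend on $x$ or $\eps$. Let $(v,v')$ and $(\tilde v,\tilde v')$ be the spins of two replicas from the corresponding Gibbs measure. Then
\begin{align*}
\partial_\eps^2U^{\eps\lambda}(t,x)&=\frac\beta2\,\e\bigl\la(v^\T\lambda v'-\tilde v^\T\lambda\tilde v')^2\bigr\ra\\
&\leq n\beta\|\lambda\|^2\,\e\bigl\la|v-\tilde v|^2+|v'-\tilde v'|^2\bigr\ra
=2n\|\lambda\|^2\Delta U^{\eps\lambda}(t,x).
\end{align*}
Since $|\nabla U^{\eps\lambda}|^2\leq2n$, Lemma \ref{LemReg} bounds the last Laplacian by $L$. Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
The maximum in (\ref{coupled0}) is bounded by the free energy in (\ref{coupled}), so (\ref{coupled0}) follows from (\ref{coupled}) by letting $\beta\to\infty$. In proving (\ref{coupled}), we apply Lemma \ref{LemGT} to step approximations of $\gamma$ and pass to the limit without further comment.

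\emph{Step 1.} Let $s=0$. Take the path $t\mapsto t\pi_r$ with parameter $\gamma(t)$. Along it, $\nabla\Xi=tI$ and $\Xi=nt^2$. Since $\nabla\Phi(0,0)=0$, Lemmas \ref{LemGT} and \ref{LemLambda} give
\[
F_N(0,Q)\leq U^\lambda(0,0)-(\lambda,Q)-n\int_0^1t\gamma\,dt\leq2P(\beta)-(\lambda,Q)+L\|\lambda\|^2 .
\]
The choice $\lambda=Q/(2L)$ proves (\ref{coupled}).

\emph{Step 2.} Now let $s$ be arbitrary and $\|Q\|\leq\delta$. By Theorem \ref{Th1} and Lemma \ref{LemOpt}(iii), $\gamma$ equals a constant $m\in(0,1]$ on $[0,\delta]$. This remains true if we decrease $\delta$, and the constants below do not depend on $\delta$. Take a singular value decomposition $Q=O_1DO_2^\T$, and put $S_j=O_jDO_j^\T\leq\delta I$. We choose the following path.
\begin{itemize}
\item Go from $0$ to $\pi_1=\bigl(\begin{smallmatrix}S_1&Q\\Q^\T&S_2\end{smallmatrix}\bigr)$ with parameter $\tilde m=m/(1+s)$.
\item Go from $\pi_1$ to $\pi_2=\bigl(\begin{smallmatrix}\delta I&Q\\Q^\T&\delta I\end{smallmatrix}\bigr)$ with parameter $m$.
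\item Follow $\bigl(\begin{smallmatrix}tI&Q\\Q^\T&tI\end{smallmatrix}\bigr)$ for $t\in[\delta,1]$ with parameter $\gamma(t)$.
\end{itemize}
The increments are positive-semidefinite and the parameters are nondecreasing. We have $\Xi(\pi_1)=(1+s)\|Q\|^2$ and $\Xi(\pi_2)=n\delta^2+s\|Q\|^2$. The correction term in Lemma \ref{LemGT} is therefore
\[
\frac m2\|Q\|^2+\frac m2\bigl(n\delta^2-\|Q\|^2\bigr)+n\int_\delta^1t\gamma\,dt=n\int_0^1t\gamma\,dt .
\]

The third part of the path produces $U_2=U^\lambda(\delta,\cdot)$, which we bound by Lemma \ref{LemLambda}. In the second part the two copies receive independent fields. Accordingly, define
\[
\Phi_j(x)=\frac1m\log\e\exp m\Phi\bigl(\delta,x+(\delta I-S_j)^{1/2}z\bigr),\qquad j=1,2 .
\]
In the first part the fields are $z^j=O_jD^{1/2}g^j$, where $g^1,g^2$ are standard Gaussian vectors with $\e g^1(g^2)^\T=sI$. Thus $z^j$ has covariance $S_j$, and $\e z^1(z^2)^\T=sQ$. By (\ref{CH}),
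\begin{equation}
\e\exp m\Phi_j(x+z^j)=\exp m\Phi(0,x).
\label{semigroup}
\end{equation}
The term linear in $\lambda$ in Lemma \ref{LemLambda} is bounded by $n\|\lambda\|$, and $\tilde m\leq m\leq1$. Expanding the two remaining steps of the recursion to second order in this term, we get
\[
U_0(0)\leq u_0+(\lambda,\hat Q)+L\|\lambda\|^2,
\]
where, with $w=\exp\tilde m\bigl(\Phi_1(z^1)+\Phi_2(z^2)\bigr)$,
\[
u_0=\frac1{\tilde m}\log\e w,\qquad \hat Q=\frac{\e\,w\,\nabla\Phi_1(z^1)\nabla\Phi_2(z^2)^\T}{\e w}.
\]

\emph{Step 3.} Gaussian hypercontractivity, in its two-function form \cite[Section 11.1]{OD}, states that $\e f_1(g^1)f_2(g^2)\leq\|f_1\|_{1+s}\|f_2\|_{1+s}$. Since $(1+s)\tilde m=m$, this inequality and (\ref{semigroup}) give $u_0\leq2\Phi(0,0)$. Optimizing over $\lambda$ in Lemma \ref{LemGT}, we obtain
\begin{equation}
F_N(s,Q)\leq2P(\beta)-c\|Q-\hat Q\|^2 .
\label{almost}
\end{equation}

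\emph{Step 4.} It remains to estimate $\hat Q$. The derivatives of $\Phi_j$ of orders one to three are bounded by $L$, and $\e|z^j|^k=O(\|Q\|^{k/2})$. Differentiate (\ref{semigroup}) in $x$ and expand in $z^j$. The linear terms have mean zero, so
\[
\nabla\Phi_j(x)=\nabla\Phi(0,x)+O(\|Q\|)=\chi x+O(|x|^2+\|Q\|).
\]
Since $\Phi_1$ and $\Phi_2$ are Lipschitz, $w/\e w=1+O(\|Q\|^{1/2})$ in $L^2$. Therefore
\[
\hat Q=\chi^2\,\e z^1(z^2)^\T+O(\|Q\|^{3/2})=s\chi^2Q+O(\|Q\|^{3/2}).
\]
By Lemma \ref{LemStable}, $\|Q-\hat Q\|\geq c\|Q\|$ when $\delta$ is small enough. Together with (\ref{almost}), this proves (\ref{coupled}).
\end{proof}

\section{Cuts of sparse random graphs}\label{Sec6}

In this section $\kappa\geq4$, and we take $\beta_0=2$. Let $G^1\sim G(N,d/N)$, and let $G^2$ be obtained from $G^1$ by resampling each pair with probability $1-s$. We call these graphs $s$-correlated. We first transfer (\ref{coupled0}) to them, by the comparison method of \cite{DMS,Sen,CGPR}.

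\begin{lemma}\label{LemOGP}
There exist $\rho\in(0,1/2)$, $s_0\in(0,1)$ and $\eta,c,d_0>0$, depending only on $\kappa$, such that the following holds for $d\geq d_0$, all large $N$ and all $s\in[0,1]$. With probability at least $1-e^{-cN}$, any colorings $\sigma^1,\sigma^2$ that are $\eta$-optimal for $G^1,G^2$ respectively satisfy
\[
\|R(\sigma^1,\sigma^2)\|\notin[\rho,2\rho],\qquad\mbox{and}\qquad\|R(\sigma^1,\sigma^2)\|<\rho\ \mbox{ if }s\leq s_0 .
\]
\end{lemma}

\begin{proof}
Let $a_{ij}$ be the edge indicators of a graph $G$ with $|G|$ edges. Put $\bar\sigma=N^{-1}\sum_i\sigma_i$ and
\[
H_G(\sigma)=-\frac1{\sqrt d}\sum_{i<j}\Bigl(a_{ij}-\frac dN\Bigr)\sigma_i\cdot\sigma_j .
\]
Since $\kappa\I(\sigma_i\neq\sigma_j)=n-\sigma_i\cdot\sigma_j$, we have
\begin{equation}
\kappa\cut_G(\sigma)=n|G|+\frac{nd}2+\sqrt d\,H_G(\sigma)-\frac{dN}2|\bar\sigma|^2 .
\label{cut}
\end{equation}

\emph{Step 1.} For any nonempty set $S\subseteq V^N\times V^N$, we claim that
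\begin{equation}
\Bigl|\e\max_S\bigl(H_{G^1}(\sigma^1)+H_{G^2}(\sigma^2)\bigr)-\e\max_S\bigl(H^1_N(\sigma^1)+H^2_N(\sigma^2)\bigr)\Bigr|\leq N\bigl(Ld^{-1/6}+o(1)\bigr),
\label{Lindeberg}
\end{equation}
uniformly in $S$ and $s$. Replace each maximum by $b^{-1}\log\sum_S\exp b(\cdot)$, at a cost of $LN/b$. The diagonal terms of $H_N$ do not depend on the configuration and have mean zero, so they can be dropped. For each $i<j$, the two coefficients of $\sigma_i\cdot\sigma_j$ are centered in both models. Their covariance matrices in the two models differ by $O(d/N^2)$. Their third absolute moments are $O(d^{-1/2}N^{-1})$ in the sparse model and $O(N^{-3/2})$ in the Gaussian one. The second and third derivatives of the smoothed maximum in these coefficients are bounded by $Lb$ and $Lb^2$. Exchanging the coefficients one pair at a time therefore costs at most $Lb^2d^{-1/2}N+o(N)$ in total. The choice $b=d^{1/6}$ gives (\ref{Lindeberg}).

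If we reveal the pairs $i<j$ one at a time, the Doob martingale of the sparse maximum has increments bounded by $L/\sqrt d$ and conditional variances bounded by $L/N$. By Freedman's inequality, for $x\leq1$ this maximum is within $xN$ of its mean with probability at least $1-2e^{-x^2N/L}$. The same two facts hold for a single graph.

\emph{Step 2.} Fix $\eta\leq1$ and let $d$ be large. By Step 1, outside an event of exponentially small probability, both graphs satisfy
\[
\max_{\Sigma_N}H_G\geq N(E_\kappa-\eta),\qquad\max_{V^N}H_G\leq LN .
\]
Balanced colorings have $\bar\sigma=0$. So (\ref{cut}) shows that every $\eta$-optimal coloring satisfies
\begin{equation}
H_G(\sigma)\geq N\bigl(E_\kappa-(\kappa+1)\eta\bigr),\qquad|\bar\sigma|^2\leq Ld^{-1/2}.
\label{nearbal}
\end{equation}

\emph{Step 3.} Let $\rho=\delta/3$, with $\delta\leq1/2$ from Theorem \ref{Th2}. Let $S$ be the set of pairs that both satisfy the second inequality in (\ref{nearbal}) and have $\|R\|\in[\rho,2\rho]$. Since $|\bar\sigma|^2/\kappa$ is the squared distance from the vector of color frequencies to the uniform one, each of these colorings can be balanced by changing at most $Ld^{-1/4}N$ spins. This changes $R$ by at most $Ld^{-1/4}$. It changes $H_N$ by at most $Ld^{-1/8}\sqrt N\,\|(g_{ij})\|_{\rm op}$, whose mean is at most $Ld^{-1/8}N$. For large $d$, the new overlap has norm in $[\rho/2,\delta]$. By (\ref{coupled0}), Gaussian concentration, and a union bound over the polynomially many overlaps,
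\begin{equation}
\e\max_S\bigl(H^1_N(\sigma^1)+H^2_N(\sigma^2)\bigr)\leq N\bigl(2E_\kappa-c\rho^2+Ld^{-1/8}+o(1)\bigr).
\label{shell}
\end{equation}

For $s=0$, the same bound holds when the condition $\|R\|\in[\rho,2\rho]$ in the definition of $S$ is replaced by $\|R\|\geq\rho$. For general $s$, write $H_N^2=sH^1_N+\sqrt{1-s^2}\,H_N'$ with $H_N'$ independent of $H^1_N$. Then $\e\max|H^2_N-H'_N|\leq LsN$. After decreasing $c$, the bound (\ref{shell}) for this larger set therefore holds for all $s\leq s_0$, where $s_0>0$ depends only on $\kappa$.

Now choose $\eta$ so that $2(\kappa+1)\eta<c\rho^2/2$, and then choose $d_0$ large. By (\ref{shell}) and Step 1, outside an event of exponentially small probability no pair in $S$ has both members satisfying the first inequality in (\ref{nearbal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Take $\eta$ and $d_0$ from Lemma \ref{LemOGP}, and let $\zeta=\rho/(4n)$. First suppose that $\A$ is deterministic. Let $p$ be its probability of returning an $\eta$-optimal coloring, and let $u$ be the probability on the right side of the theorem. Consider the stationary Markov chain $G_0,G_1,\ldots,G_J$ in which each step resamples every pair with probability $\eps_N$, where
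\[
J=\bigl\lceil\eps_N^{-1}\log(1/s_0)\bigr\rceil=o(N).
\]
Put $\sigma^j=\A(G_j)$. Call step $j$ good if $\sigma^{j-1}$ and $\sigma^j$ are $\eta$-optimal for their graphs and $\dist(\sigma^{j-1},\sigma^j)\leq\zeta N$.

The transition kernel is reversible and positive-semidefinite, so two consecutive outputs are both $\eta$-optimal with probability at least $p^2$. Hence each step is good with probability at least $p^2-u$. For a symmetric matrix $M$ with nonnegative entries and a unit vector $x$ with nonnegative entries, the Blakley-Roy inequality \cite{BR} states that $x^\T M^Jx\geq(x^\T Mx)^J$. We apply it with $x$ equal to the square root of the stationary distribution, and with $M$ equal to the symmetrized kernel restricted to good steps. This gives
\[
\p(\mbox{all $J$ steps are good})\geq(p^2-u)_+^J .
\]
Lower bounds of this kind were used for the same purpose in \cite{HS}.

On the other hand, $G_0$ and $G_j$ are $(1-\eps_N)^j$-correlated, and $(1-\eps_N)^J\leq s_0$. With probability at least $1-Je^{-cN}$, the conclusion of Lemma \ref{LemOGP} holds for all the pairs $(G_0,G_j)$ with $1\leq j\leq J$. Suppose that it does, and that all steps are good. The sequence $\|R(\sigma^0,\sigma^j)\|$ starts at a value of at least $\tr R(\sigma^0,\sigma^0)/\sqrt n=\sqrt n>2\rho$. It ends below $\rho$, and it changes by at most $2n\zeta<\rho$ at each step. It must then visit $[\rho,2\rho]$, which is impossible. Hence $(p^2-u)_+^J\leq Je^{-cN}$, and
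\[
p^2\leq u+2e^{-cN/J}=u+o(1).
\]
The error term does not depend on the algorithm. For a randomized algorithm, apply this bound for each value of the seed and average, using Jensen's inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Auffinger, A., Chen, W.-K.: On properties of Parisi measures. Probab. Theory Related Fields \textbf{161} (2015).

\bibitem{ACZ} Auffinger, A., Chen, W.-K., Zeng, Q.: The SK model is infinite step replica symmetry breaking at zero temperature. Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{BS} Bates, E., Sohn, Y.: Parisi formula for balanced Potts spin glass. Comm. Math. Phys. \textbf{405} (2024).

\bibitem{BR} Blakley, G.R., Roy, P.: A H\"older type inequality for symmetric matrices with nonnegative entries. Proc. Amer. Math. Soc. \textbf{16} (1965).

\bibitem{ChenPDE} Chen, H.-B.: Parisi PDE and convexity for vector spins. arXiv:2311.10446 (2023).

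\bibitem{ChenPotts} Chen, H.-B.: On Parisi measures of Potts spin glasses with correction. arXiv:2311.11699 (2023).

\bibitem{CGPR} Chen, W.-K., Gamarnik, D., Panchenko, D., Rahman, M.: Suboptimality of local algorithms for a class of max-cut problems. Ann. Probab. \textbf{47} (2019).

\bibitem{CHL} Chen, W.-K., Handschy, M., Lerman, G.: On the energy landscape of the mixed even $p$-spin model. Probab. Theory Related Fields \textbf{171} (2018).

\bibitem{dH} de Haan, L.: A spectral representation for max-stable processes. Ann. Probab. \textbf{12} (1984).

\bibitem{DMS} Dembo, A., Montanari, A., Sen, S.: Extremal cuts of sparse random graphs. Ann. Probab. \textbf{45} (2017).

\bibitem{DK} Dey, P.S., Kang, T.: Fluctuations in the Potts spin glass model at high temperature. arXiv:2610.19356 (2026).

\bibitem{AMS} El Alaoui, A., Montanari, A., Sellke, M.: Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree. Random Structures Algorithms \textbf{63} (2023).

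\bibitem{ES} Elderfield, D., Sherrington, D.: The curious case of the Potts spin glass. J. Phys. C \textbf{16} (1983).

\bibitem{GJW} Gamarnik, D., Jagannath, A., Wein, A.S.: Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics. SIAM J. Comput. \textbf{53} (2024).

\bibitem{GS} Gamarnik, D., Sudan, M.: Limits of local algorithms over sparse random graphs. Ann. Probab. \textbf{45} (2017).

\bibitem{GKS} Gross, D.J., Kanter, I., Sompolinsky, H.: Mean-field theory of the Potts glass. Phys. Rev. Lett. \textbf{55} (1985).

\bibitem{Gue} Guerra, F.: Broken replica symmetry bounds in the mean field spin glass model. Comm. Math. Phys. \textbf{233} (2003).

\bibitem{HS} Huang, B., Sellke, M.: Strong low degree hardness for stable local optima in spin glasses. Preprint (2025).

\bibitem{JT} Jagannath, A., Tobasco, I.: Some properties of the phase diagram for mixed $p$-spin glasses. Probab. Theory Related Fields \textbf{167} (2017).

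\bibitem{Kim} Kim, H.: Color symmetry in the Potts spin glass at high temperature. arXiv:2603.01435 (2026).

\bibitem{Lop} Lopatto, P.: Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756 (2026).

\bibitem{Mai} Mai, J.-F.: Canonical spectral representation for exchangeable max-stable sequences. Extremes \textbf{23} (2020).

\bibitem{Mon} Montanari, A.: Optimization of the Sherrington-Kirkpatrick Hamiltonian. Proceedings of FOCS (2019).

\bibitem{MSS} Mossel, E., Sly, A., Sohn, Y.: Exact phase transitions for stochastic block models and reconstruction on trees. arXiv:2212.03362 (2022).

\bibitem{Mou} Mourrat, J.-C.: Color symmetry breaking in the Potts spin glass. Preprint (2024).

\bibitem{OD} O'Donnell, R.: Analysis of Boolean Functions. Cambridge University Press (2014).

\bibitem{OAI} OpenAI: Full support of the zero-temperature Sherrington-Kirkpatrick order parameter. Preprint, github.com/openai/math (2026).

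\bibitem{SKbook} Panchenko, D.: The Sherrington-Kirkpatrick Model. Springer (2013).

\bibitem{Pan} Panchenko, D.: Free energy in the Potts spin glass. Ann. Probab. \textbf{46} (2018).

\bibitem{Sen} Sen, S.: Optimization on sparse random hypergraphs and spin glasses. Random Structures Algorithms \textbf{53} (2018).

\bibitem{Sly} Sly, A.: Reconstruction for the Potts model. Ann. Probab. \textbf{39} (2011).

\bibitem{Tal} Talagrand, M.: Mean Field Models for Spin Glasses, Volume II. Springer (2011).

\bibitem{Zhou} Zhou, Y.: On the Gardner transition in the Ising pure $p$-spin glass II. arXiv:2608.06523 (2026).

\end{thebibliography}

\end{document}
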